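# Pseudoconvex domains of finite type in ℂ² are uniformly squeezing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the squeezing function of every smoothly bounded pseudoconvex domain of finite type in $\mathbb C^2$ has a positive lower bound. The same holds in $\mathbb C^n$ when the Levi form has corank at most one. Neither finite type nor the corank condition can be dropped. We also prove a uniform lower bound for all polynomial models of a given degree. In particular, every Kohn–Nirenberg domain is biholomorphic to a bounded domain.

## 1. Introduction

An *embedding* is an injective holomorphic map between open subsets of $\mathbb C^n$. The squeezing function [DGZ1] of a domain $\Omega\subset\mathbb C^n$ is
$$S_\Omega(q)=\sup\{r:\ \text{there is an embedding } f:\Omega\to\mathbb B^n,\ f(q)=0,\ f(\Omega)\supset r\mathbb B^n\},$$
with $S_\Omega=0$ if there is no such embedding. The domain is *uniformly squeezing*, or *holomorphic homogeneous regular*, if $\inf S_\Omega>0$ [LSY, Y].

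Nikolov and Verma [NV] showed that the Fridman functions satisfy $S_\Omega\le H^c_\Omega\le H^k_\Omega$. Ng, Tang and Tsai [NTT] related these functions to the injectivity radius, and called a manifold *uniformly thick* when its Fridman function is bounded below. A basic problem is to decide which domains have such lower bounds.

**Previous results.** Uniform squeezing is known for:

- bounded homogeneous domains, bounded domains covering compact manifolds, and Teichmüller spaces [LSY, Y];
- bounded convex domains [Fr, KZ] and $\mathbb C$-convex domains [NA];
- strongly pseudoconvex domains [DGZ2, DFW, KZ];
- domains that are "well-convexifiable" at each weakly pseudoconvex point [Bh].

Qin [Q] recently proved that, for smoothly bounded pseudoconvex domains, the boundary limit $1$ characterizes strong pseudoconvexity.

Fornæss and Rong [FR] asked whether $S_\Omega$ is bounded below near every point of finite type. They gave counterexamples in $\mathbb C^3$, at points of Levi corank two. To my knowledge the case of $\mathbb C^2$ has remained open. The earlier boundary methods rely on convexity, whereas a finite type point need not even have a holomorphic support function [KN]. Ahn, Gaussier and Kim [AGK] record as open the more basic question of whether every Kohn–Nirenberg domain is biholomorphic to a bounded domain.

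**New results.** Smooth means $C^\infty$, and type means D'Angelo type.

**Theorem A.** *Let $\Omega\subset\mathbb C^n$, $n\ge2$, be a smoothly bounded pseudoconvex domain of finite type whose Levi form has at most one zero eigenvalue at each boundary point. Then $\inf S_\Omega>0$. In particular, this holds for every smoothly bounded pseudoconvex domain of finite type in $\mathbb C^2$.*

These domains are therefore uniformly thick in both senses of [NTT]. By [Y], their Carathéodory, Kobayashi, Bergman and Kähler–Einstein metrics are uniformly equivalent, and the last two have bounded geometry. (In $\mathbb C^2$, the equivalence of the first three is due to Catlin [Ca2].) Theorem A follows from a local statement.

**Theorem B.** *Let $\Omega\subset\mathbb C^n$ be a bounded domain whose closure has a basis of Stein neighborhoods. Suppose that $\partial\Omega$ is smooth and pseudoconvex near $p$, has finite type at $p$, and has Levi rank at least $n-2$ at $p$. Then $\liminf_{q\to p}S_\Omega(q)>0$.*

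There is no restriction on how $q$ approaches $p$. The bounds in Theorems A and B depend on $\Omega$. For models we obtain a universal bound.

**Theorem C.** *For $n,m\ge2$ there is $c(n,m)>0$ such that, for every real, subharmonic, non-harmonic polynomial $P$ on $\mathbb C$ of degree at most $m$, the domain*
$$M_P=\{(z,\zeta,w)\in\mathbb C\times\mathbb C^{n-2}\times\mathbb C:\ \operatorname{Re}w+P(z)+|\zeta|^2<0\}$$
*satisfies $S_{M_P}\ge c(n,m)$. In particular, $M_P$ is biholomorphic to a bounded domain.*

This answers the question in [AGK]. It applies, for example, to $\{\operatorname{Re}w+|z|^8+\frac{15}{7}|z|^2\operatorname{Re}z^6<0\}$.

**Theorem D.** *There is a smoothly bounded pseudoconvex domain in $\mathbb C^2$ with $\inf S_\Omega=0$.*

Together with [FR], this shows that neither the type nor the corank hypothesis can be removed from Theorem A.

**Method.** We magnify a tiny neighborhood of $q$ to a small but fixed size, by an embedding uniformly close to the identity. On a homogeneous model, such an embedding is built from a holomorphic logarithm of the dilation group (§§3–4). It is globalized by Forstnerič's splitting lemma (§5). Tangential approach produces several scales, which we treat by induction on the type (§§6–7).

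The bumping lemma and the idea of a Riemann surface of sectors go back to Bedford and Fornæss [BF]. Combining dumbbell-shaped maps with the splitting lemma is an idea from [FW, DFW]. The normal forms and scalings are of the kind used in [Ca2, Ch].

## 2. Notation

Write $x=(z,\zeta,w)$, $w=u+iv$ and $\mathbf e=(0,0,1)$. The variable $\zeta$ is absent if $n=2$. Euclidean balls are denoted $B(x,r)$, and $B_r=B(0,r)$. For a real function $P$ on $\mathbb C$, put
$$\rho_P=u+P(z)+|\zeta|^2 .$$

Throughout, $H$ is a real, subharmonic, non-harmonic homogeneous polynomial of degree $m$. Since $0\not\equiv\Delta H\ge0$, the degree $m$ is even. For $\sigma\in\mathbb C$ and $\lambda>0$, set
$$\delta_\sigma x=(e^{\sigma/m}z,\ e^{\sigma/2}\zeta,\ e^\sigma w),\qquad \lambda\cdot x=\delta_{\log\lambda}x,\qquad N(x)=|z|^m+|\zeta|^2+|w|.$$
Both $N$ and $\rho_H$ are multiplied by $\lambda$ under $x\mapsto\lambda\cdot x$. The cones
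$$\mathcal C(\varepsilon)=\{\rho_H<\varepsilon N\},\qquad\varepsilon>0,$$
are open neighborhoods of $\{\rho_H\le0\}\setminus\{0\}$.

We often use the following consequence of the Cauchy estimates.

**(E)** Let $U'\Subset U$ be open, and let $G:U\to\mathbb C^n$ be holomorphic and uniformly close enough to the identity. Then $G(U)\supset U'$, and $G$ is injective and 2-Lipschitz on $U'$. Moreover $G(B(x,c))\supset B(G(x),c/2)$ whenever $B(x,c)\subset U'$.

## 3. A holomorphic logarithm on homogeneous models

**Lemma 1.** *There is a function $J(re^{i\theta})=r^m\phi(\theta)$, with $\phi$ smooth and positive, such that $\Delta(H-\tau J)>0$ on $\mathbb C\setminus\{0\}$ for all small $\tau>0$.*

*Proof.* Write $\Delta H=r^{m-2}k(\theta)$. The function $k\ge0$ has finitely many zeros on the circle. Choose $\phi>0$ with $\phi''+m^2\phi<0$ near these zeros. Then $k-\tau(\phi''+m^2\phi)>0$ everywhere for small $\tau>0$. ∎

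Fix such a function $Q=H-\tau J$. It is $C^1$ and subharmonic on $\mathbb C$. In this section we work in $\mathbb C^2$, with
$$\varrho(z,w)=\operatorname{Re}w+Q(z),\qquad M=\{\varrho<0\}.$$

**Proposition 2.** *There are a Riemann surface $\mathcal R$, continuous functions $\alpha\le0\le\beta$ on $\mathcal R$ with $0<\beta-\alpha\le\pi$, and a holomorphic map $\Phi:\mathcal R\times\mathbb C\to\mathbb C^2\setminus\{0\}$ such that:*

1. *$\Phi(\xi,s+\sigma)=\delta_\sigma\Phi(\xi,s)$;*
2. *$\Phi$ maps $\{\alpha(\xi)<\operatorname{Im}s<\beta(\xi)\}$ onto $M$;*
3. *$g_\xi(y)=-\varrho(\Phi(\xi,iy))$ is nonnegative and concave on $[\alpha(\xi),\beta(\xi)]$;*
4. *$\Phi$ is injective on $\mathcal T=\{\alpha(\xi)-1<\operatorname{Im}s<\beta(\xi)+1\}$.*

*Proof. Step 1: orbits.* For $x=(z,w)\ne0$ let $f_x(\theta)=\varrho(\delta_{i\theta}x)$, so that $\varrho(\delta_\sigma x)=e^{\operatorname{Re}\sigma}f_x(\operatorname{Im}\sigma)$. Subharmonicity and homogeneity of $Q$ give $f_x''+f_x\ge0$. By variation of constants,
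$$f_x(\theta+t)\ge f_x(\theta)\cos t+f_x'(\theta)\sin t\qquad(|t|\le\pi).\tag{3.1}$$

Taking $t=\pi$ shows that each component of $\{f_x<0\}$ has length at most $\pi$. Applying (3.1) at an endpoint of a component shows that the endpoint is a simple zero, and that $f_x>0$ on the adjacent open interval of length $\pi$. Hence
$$\text{distinct components of }\{f_x<0\}\text{ are at distance at least }\pi.\tag{3.2}$$
On each component, $f_x''\ge-f_x>0$.

*Step 2: the leaf space.* For $x\in M$, let $I_x$ be the component containing $0$. Its endpoints depend continuously on $x$. The *leaves* $\{\delta_\sigma x:\operatorname{Im}\sigma\in I_x\}$ partition $M$.

By strict convexity, each leaf contains exactly one point $y$ with $f_y(0)=-1$ and $f_y'(0)=0$. For the leaf through $x$ this point is $\delta_{\sigma(x)}x$, where $\sigma(x)$ is continuous in $x$. These points form the graph
$$w=-1-Q(z)+\tfrac im\,\partial_\theta Q(z),\qquad z\in\mathbb C,$$
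where $\partial_\theta$ is the angular derivative. So the space $\mathcal R$ of leaves is homeomorphic to $\mathbb C$.

Let $x(\xi)$ be a small holomorphic disc in $M$ transverse to the leaves. If $x(\xi)$ and $x(\xi')$ lie on one leaf, they differ by $\delta_\sigma$ with $\sigma=\sigma(x(\xi))-\sigma(x(\xi'))$ small. The inverse function theorem then gives $\xi=\xi'$. Also, $\delta_\sigma x=x$ forces $\sigma\in2\pi i\mathbb Z$. Therefore
$$(\xi,\sigma)\mapsto\delta_\sigma x(\xi),\qquad\operatorname{Im}\sigma\in I_{x(\xi)},$$
is a biholomorphism onto an open union of leaves.

Two such charts are related by a holomorphic change of $\xi$ and the addition to $\sigma$ of a holomorphic function of $\xi$. Thus $\mathcal R$ is a simply connected open Riemann surface. Solving the additive Cousin problem on $\mathcal R$ gives a holomorphic function $s$ on $M$ with $s(\delta_\sigma x)=s(x)+\sigma$ along each leaf.

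Put $\Phi(\xi,s')=\delta_{s'-s(x)}x$, where $x$ is any point of the leaf $\xi$. Let $(\alpha(\xi),\beta(\xi))$ be the range of $\operatorname{Im}s$ on that leaf. Properties 1–3 follow.

*Step 3: arranging $\alpha\le0\le\beta$.* We claim that $\beta$ is superharmonic. Take a closed coordinate disc $D$ so small that
$$\min_D\beta-\operatorname{osc}_D\beta>\max_D\alpha.$$
Let $\operatorname{Im}h$ be the harmonic extension of $\beta|_{\partial D}$, with $h$ holomorphic in the interior. Suppose $c=\max_D(\operatorname{Im}h-\beta)>0$. Then $\alpha<\operatorname{Im}h-c\le\beta$. The subharmonic function $\varrho(\Phi(\xi,h(\xi)-ic))$ is thus nonpositive, vanishes at an interior point, and is negative near $\partial D$. This is impossible, which proves the claim. In the same way, $\alpha$ is subharmonic.

By Perron's method, the upper envelope of the subharmonic minorants of $\beta$ is harmonic. It lies between $\alpha$ and $\beta$. Since $\mathcal R$ is simply connected, it is the imaginary part of a holomorphic function. Subtracting this function from $s$ gives $\alpha\le0\le\beta$.

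*Step 4: injectivity.* Suppose $y=\Phi(\xi_1,s_1)=\Phi(\xi_2,s_2)$, with both arguments in $\mathcal T$. The two intervals $(\alpha(\xi_k),\beta(\xi_k))-\operatorname{Im}s_k$ are components of $\{f_y<0\}$, and both meet $(-1,1)$. By (3.2) they coincide. For $\theta$ in this interval, the point $\delta_{i\theta}y\in M$ has coordinates $(\xi_k,s_k+i\theta)$ for both $k$. Hence $(\xi_1,s_1)=(\xi_2,s_2)$. ∎

## 4. Compressing a range of scales

The following maps are nearly the identity at scales $N\ll T$ and nearly a dilation at scales $N\gg A$. They compress all scales between $T$ and $A$ to scale $T$.

**Proposition 3.** *For every $\varepsilon>0$ there are $\varepsilon'\in(0,1)$ and embeddings*
$$\Theta_{A,T}:\mathcal C(\varepsilon')\to\mathcal C(\varepsilon),\qquad0<T<A\le\infty,$$
*with the following properties.*

*(i) With constants independent of $x,A,T$,*
$$N(\Theta_{A,T}x)\asymp N(x)\,\frac{1+N(x)/A}{1+N(x)/T}.$$

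*(ii) As $T\to\infty$, $\Theta_{A,T}\to\mathrm{id}$ uniformly on bounded subsets of $\mathcal C(\varepsilon')$, uniformly in $A>T$.*

*(iii) As $A\to0$, $(A/T)\cdot\Theta_{A,T}\to\mathrm{id}$ uniformly on bounded subsets of $\mathcal C(\varepsilon')$, uniformly in $T<A$.*

*(iv) $\Theta_{\lambda A,\lambda T}(\lambda\cdot x)=\lambda\cdot\Theta_{A,T}(x)$ for all $\lambda>0$.*

*Proof. Step 1: contraction along the leaves.* Choose $Q=H-\tau J$ with $\tau\max\phi<\varepsilon$. Then $\{\rho_Q\le0\}\setminus\{0\}\subset\mathcal C(\varepsilon)$. By Proposition 2, $(\xi,s,\zeta)$ are holomorphic coordinates on the open set $V=\{x:(z,w)\in\Phi(\mathcal T)\}$, and $|\operatorname{Im}s|<5$ there.

The compact set $K=\{\rho_H\le0,\ N=1\}$ lies in $V$, and $\alpha\le\operatorname{Im}s\le\beta$ on $K$. Indeed, if $z\ne0$ then $(z,w)\in M$. If $z=0$, then $w\ne0$ and $(0,w)=\delta_\sigma(0,-1)$ with $|\operatorname{Im}\sigma|\le\pi/2$.

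For $x\in V$, $0\le\kappa\le1$ and $\omega\in\mathbb C$, let $L(x,\kappa,\omega)\in V$ be the point with coordinates
$$\big(\xi,\ \ i\kappa\operatorname{Im}s,\ \ \omega e^{-\operatorname{Re}s/2}\zeta\big).$$
It does not change when $x$ is replaced by $\lambda\cdot x$.

Let $x\in K$, $y=\operatorname{Im}s$ and $|\omega|^2\le\kappa$. Since $\rho_Q(x)\le0$, we have $e^{-\operatorname{Re}s}|\zeta|^2\le g_\xi(y)$. Concavity and $g_\xi(0)\ge0$ give $g_\xi(\kappa y)\ge\kappa g_\xi(y)$. Hence $\rho_Q(L)\le0$, and so $L\in\mathcal C(\varepsilon)$.

By compactness and homogeneity, there are $\varepsilon'\in(0,1)$ and $\gamma\in(0,1/5)$ such that $\mathcal C(\varepsilon')\subset V$, $e^{\operatorname{Re}s}\asymp N$ on $\mathcal C(\varepsilon')$, and
$$\{L(x,\kappa,\omega):\ x\in\mathcal C(\varepsilon'),\ 0\le\kappa\le1,\ |\omega|^2\le\kappa+20\gamma\}\Subset\mathcal C(\varepsilon).\tag{4.1}$$

*Step 2: a map of the strip.* On $|\operatorname{Im}s|<5$ put $t=e^{\gamma s}$, so that $\operatorname{Re}t>0$. With $a=A^\gamma$ and $b=T^\gamma$, define
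$$\psi(s)=s+\frac1\gamma\Big[\log\Big(1+\frac ta\Big)-\log\Big(1+\frac tb\Big)\Big],\qquad\text{so that}\qquad\psi'(s)=\frac t{t+a}+\frac b{t+b}.$$
The terms involving $a$ vanish if $A=\infty$. We have $\operatorname{Re}\psi'>0$, so $\psi$ is injective on the convex strip. Also $|\psi''|\le2\gamma$. On the real axis, $\psi$ is real and $0<\psi'\le1$.

The numbers $0,\ \arg(1+t/a),\ \arg(1+t/b),\ \arg t$ are in monotone order. Therefore
$$\operatorname{Im}\psi(s)=\kappa\operatorname{Im}s\quad\text{with }0\le\kappa\le1,$$
where $\kappa$ is the mean of $\operatorname{Re}\psi'$ over the segment from $\operatorname{Re}s$ to $s$. The bound on $\psi''$ gives
$$|\psi'(s)|\le\psi'(\operatorname{Re}s)+10\gamma\le\kappa+20\gamma.$$

*Step 3: the embedding.* In the coordinates of $V$, define
$$\Theta_{A,T}(\xi,s,\zeta)=\big(\xi,\ \psi(s),\ \psi'(s)^{1/2}e^{(\psi(s)-s)/2}\zeta\big).$$
Since $\alpha\le0\le\beta$ and $0\le\kappa\le1$, we have $(\xi,\psi(s))\in\mathcal T$. So $\Theta_{A,T}$ is an embedding of $V$ into $V$.

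Moreover $\Theta_{A,T}(x)=e^{\operatorname{Re}\psi(s)}\cdot L(x,\kappa,\omega)$ with $|\omega|^2=|\psi'(s)|$. By (4.1), the map sends $\mathcal C(\varepsilon')$ into $\mathcal C(\varepsilon)$, and $N(\Theta_{A,T}x)\asymp e^{\operatorname{Re}\psi(s)}$. Because $\operatorname{Re}t>0$, we have $|1+t/a|^{1/\gamma}\asymp1+N(x)/A$, and similarly for $b$ and $T$. This proves (i). Property (iv) follows from the formula.

The point $\Theta_{A,T}(x)$ is obtained from $\delta_{\psi(s)-s}x$ by multiplying its $\zeta$-component by $\psi'(s)^{1/2}$. As $N(x)/T\to0$, we have $\psi-s\to0$ and $\psi'\to1$. This gives (ii).

As $N(x)/A\to\infty$, we have $\psi-s+\log(A/T)\to0$ and $\psi'\to1$. This gives (iii) where $N(x)\ge\sqrt A$. Where $N(x)\le\sqrt A$, (i) gives $N((A/T)\cdot\Theta_{A,T}x)\lesssim A+\sqrt A$, so both $x$ and its image tend to $0$. ∎

We also need pseudoconvex neighborhoods of a model that are thin on a compact set but contain a cone at infinity.

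**Lemma 4.** *Let $P$ be a real subharmonic polynomial whose top-degree part is $H$, and let $Z\subset\{\rho_P>0\}$ be compact. There are a pseudoconvex open set $W\subset\mathbb C^n\setminus Z$ and numbers $\varepsilon>0$, $N_0\ge2$ such that*
$$W\supset\{\rho_P\le0\}\cup\{\rho_H\le2\varepsilon N,\ N\ge N_0\}.$$

*Proof.* Put $\langle z\rangle=1+|z|$. Take $Q$ as in §3, and let $Q_1$ be its convolution with a smooth compactly supported probability density. Then
$$\Delta Q_1\gtrsim\langle z\rangle^{m-2},\qquad|\nabla Q_1|+|Q_1-Q|\lesssim\langle z\rangle^{m-1}.$$
Since $H-Q\gtrsim|z|^m$, we can subtract a constant from $Q_1$ to obtain $Q_1\le P$. Let $\varphi=(1-\mu)P+\mu Q_1$, with $\mu\in(0,1)$ so small that $\rho_\varphi>0$ on $Z$. Set
$$F=(1,|z|^m,|\zeta|^2,v)\in\mathbb R^4,\qquad g=|F|,\qquad W=\{\rho_\varphi<\eta g\}.$$
Then $W\supset\{\rho_P\le0\}$, and $W\cap Z=\emptyset$ for small $\eta\in(0,1/2)$.

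The boundary of $W$ is a smooth graph. For a vector $X$ at a boundary point, put $\|X\|^2=\langle z\rangle^{m-2}|X_z|^2+|X_\zeta|^2$. The values of $\partial\varphi$, $\partial|z|^m$ and $\partial|\zeta|^2$ on $X$ are $O(g^{1/2}\|X\|)$. If $X$ is complex tangential, the equation $\partial\rho_\varphi(X)=\eta\,\partial g(X)$ then gives $|X_w|\lesssim g^{1/2}\|X\|$. Writing $\mathcal L$ for the complex Hessian, we obtain
$$|\mathcal Lg(X)|\lesssim|\mathcal LF(X)|+|\partial F(X)|^2/g\lesssim\|X\|^2,\qquad\mathcal L\rho_\varphi(X)\gtrsim\|X\|^2,$$
with constants independent of $\eta$. So $W$ is pseudoconvex for small $\eta$. Fix such an $\eta$.

Outside $W$ we have $\rho_\varphi\ge\eta g$ and $|u|\le\rho_\varphi+Cg$. Hence $\rho_P\ge\rho_\varphi\ge4\varepsilon N$ there, for some $\varepsilon>0$. Since $|\rho_P-\rho_H|\le\varepsilon N$ for large $N$, the remaining inclusion follows. ∎

## 5. Magnification and gluing

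Let $\rho_j\to\rho$ be continuous real functions converging uniformly on a neighborhood $U$ of $0$. Put $D_j=\{x\in U:\rho_j<0\}$, and let $q_j\in D_j$ tend to $0$.

**Definition.** The sequence $(D_j,q_j)$ is *magnifiable* if there are an open neighborhood $U_0\subset U$ of $0$ and an open set $E\supset\{x\in U_0:\rho\le0\}\setminus\{0\}$ with the following property. For every $\eta>0$ there are $c>0$ and, for all large $j$, embeddings $F_j:X_j\to\mathbb C^n$ such that:

(a) $X_j\supset D_j\cap U_0$, and each compact subset of $E$ lies in $X_j$ for large $j$;

(b) $|F_j-\mathrm{id}|<\eta$ on $X_j$;

(c) $F_j(D_j\cap U_0)\supset B(F_j(q_j),c)$.

It is essential that $E$ does not depend on $\eta$, and that $c$ does not depend on $j$.

We use the following theorem of Forstnerič [Fo, Theorem 4.1]. The maps $\Lambda',\Lambda''$ are the inverses of his maps, restricted to slightly smaller neighborhoods.

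**Splitting lemma.** *Let $K',K''\subset\mathbb C^n$ be compact. Suppose that $K'\cup K''$ has a basis of Stein neighborhoods and that $\overline{K'\setminus K''}\cap\overline{K''\setminus K'}=\emptyset$. Let $E_1$ be an open neighborhood of $K'\cap K''$. Then there are open sets $V'\supset K'$ and $V''\supset K''$ with the following property. For each $\eta>0$ and each embedding $F:E_1\to\mathbb C^n$ close enough to the identity, there are embeddings $\Lambda'$ of $V'$ and $\Lambda''$ of $V''$, within $\eta$ of the identity, such that $\Lambda'=\Lambda''\circ F$ near $K'\cap K''$.*

**Lemma 5.** *Let $(D_j,q_j)$ be magnifiable. For every small $r>0$ there are $\theta\in(0,r)$ and a compact set $Z\subset\{\rho>0\}$ with the following property. Suppose that:*

- *$W$ is a pseudoconvex open set disjoint from $Z$;*
- *$Y_j$ are open sets contained in one compact subset of $W$;*
- *$G_j:B_{7r}\to\mathbb C^n$ are holomorphic, $|G_j-\mathrm{id}|<\theta$, and $Y_j\cap B_{4r}=G_j(D_j\cap B_{5r})\cap B_{4r}$.*

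*Then for every $\eta>0$ there are $c>0$ and, for large $j$, embeddings $\widetilde F_j:Y_j\to\mathbb C^n$ with*
$$|\widetilde F_j-\mathrm{id}|<\eta,\qquad\widetilde F_j(Y_j\cap B_{3r})\supset B\big(\widetilde F_j(G_jq_j),c\big).$$

*Proof.* Assume $\overline{B_{7r}}\subset U_0$, and let $\Sigma=\{r\le|x|\le4r\}$. Choose open sets with
$$\Sigma\cap\{\rho\le0\}\subset E_1\Subset E_2\Subset E\cap B_{5r},$$
and put $Z=\Sigma\setminus E_1$. Take $\theta$ so small that (E) applies to the pairs $B_{6r}\Subset B_{7r}$ and $E_1\Subset E_2$.

Let $K$ be an $\mathcal O(W)$-convex compact set containing all $Y_j$. It has a basis of Stein neighborhoods. The sets
$$K'=K\cap\{|x|\ge2r\},\qquad K''=K\cap\{|x|\le3r\}$$
satisfy the hypotheses of the splitting lemma, and $K'\cap K''\subset W\cap\Sigma\subset E_1$.

We may assume $\eta<r/2$. Take maps $F_j$ from the definition, with a small tolerance $\eta_1$ and radius $c_1\le\eta_1$. The maps $F_j^*=G_jF_jG_j^{-1}$ are embeddings of $G_j(X_j\cap B_{5r})$ within $2\eta_1$ of the identity. For large $j$ their domains contain $E_1\cup(Y_j\cap B_{4r})$. For small $\eta_1$, apply the splitting lemma to $F_j^*|_{E_1}$ and define
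$$\widetilde F_j=\begin{cases}\Lambda_j'&\text{on }Y_j\cap\{|x|>2r\},\\ \Lambda_j''\circ F_j^*&\text{on }Y_j\cap\{|x|<3r\}.\end{cases}$$
If $\eta_1$ is small enough, this is a well-defined holomorphic map within $\eta$ of the identity.

Two points with the same image are less than $r$ apart, so they both lie in one of the two regions. Each formula is injective, so $\widetilde F_j$ is injective.

Finally, the $F_j$-preimage of $B(F_jq_j,c_1)$ lies in $D_j\cap B(q_j,3\eta_1)$. For small $\eta_1$ and large $j$ it therefore lies in $D_j\cap B_r$. Applying (E) to $G_j$ and then to $\Lambda_j''$ gives the required ball, with $c=c_1/4$. ∎

## 6. Passing through one scale

Let $P$ be a real subharmonic polynomial with top-degree part $H$. Let $D_j=\{\rho_j<0\}$, where the $\rho_j$ are continuous on open sets exhausting $\mathbb C^n$ and converge locally uniformly to $\rho_P$. Let $q_j=-d_j\mathbf e\in D_j$, with $d_j\to d\in[0,1]$.

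**Lemma 6.** *Suppose that $d>0$, or that $d=0$ and $(D_j,q_j)$ is magnifiable. Then one can choose $\varepsilon$, and with it $\varepsilon'$ and $\Theta$ as in Proposition 3, so that for every $C_1>0$ there are $h,N_1,T>0$ with the following property.*

*Let $X_j$ be open sets and $A_j\in(T,\infty]$. Suppose that $N/A_j$ is bounded on $X_j$ uniformly in $j$, and that*
$$X_j\subset\{\rho_H<\tfrac12\varepsilon'N+C_1\},\qquad X_j\cap\{N\le N_1\}=D_j\cap\{N\le N_1\}.\tag{6.1}$$
*Then the maps*
$$G_j(x)=\Theta_{A_j,T}(x-h\mathbf e)+h\mathbf e$$
*embed $X_j$ onto uniformly bounded sets $Y_j$. Moreover, for every $\eta>0$ there are $c>0$ and, for large $j$, embeddings $\widetilde F_j:Y_j\to\mathbb C^n$ with $|\widetilde F_j-\mathrm{id}|<\eta$ and*
$$\widetilde F_jG_j\big(D_j\cap\{N\le N_1\}\big)\supset B\big(\widetilde F_jG_j(q_j),c\big).$$

*Proof.* If $d=0$, take $r,\theta,Z$ from Lemma 5, with $B_{7r}\subset\{N<2\}$. If $d>0$, take $Z=\emptyset$ and choose $r$ with $\overline{B(-d\mathbf e,3r)}\subset M_P\cap\{N<2\}$. In this case choose $\theta$ so that (E) applies to the balls of radii $2r$ and $3r$ about $-d\mathbf e$. In both cases, take $W,\varepsilon,N_0$ from Lemma 4.

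Let $O=\{\rho_H<\frac12\varepsilon'N+C_1\}$. Enlarging $C_1$, we may assume $O\supset\{N\le2\}$. Put $h=2C_1$. For $x\in O$ and $y=x-h\mathbf e$, we have $|N(x)-N(y)|\le h$, and so
$$\rho_H(y)=\rho_H(x)-h<\tfrac12\varepsilon'N(y).$$
Thus $y\in\mathcal C(\varepsilon')$, and $G(x)=\Theta_{A,T}(y)+h\mathbf e$ is an embedding of $O$.

By Proposition 3(i),
$$\min(N(y),T)\lesssim N(\Theta_{A,T}y)\lesssim T\,(1+N(y)/A).\tag{6.2}$$
Since $\Theta_{A,T}y\in\mathcal C(\varepsilon)$, the lower bound gives a number $N_1\ge2$ such that, for all $A>T\ge N_1$,
$$G(O\cap\{N>N_1\})\subset\{\rho_H\le2\varepsilon N,\ N\ge N_0\}.\tag{6.3}$$
The right side is closed in $\mathbb C^n$ and contained in $W$.

Choose $\theta_1\in(0,\theta)$ such that the closed $2\theta_1$-neighborhood of the compact set $\{\rho_P\le0,\ N\le N_1\}$ lies in $W$. By Proposition 3(ii), we can fix $T\ge N_1$ so that, for all $A>T$,
$$|G-\mathrm{id}|<\theta_1\quad\text{on }O\cap\{N\le N_1\}.\tag{6.4}$$

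The upper bound in (6.2) shows that the $Y_j$ are uniformly bounded. By (6.1), (6.3), (6.4) and the convergence $\rho_j\to\rho_P$, they lie in one compact subset of $W$ for large $j$.

If $d=0$, then (6.1), (6.3) and (6.4) also give $Y_j\cap B_{4r}=G_j(D_j\cap B_{5r})\cap B_{4r}$, and Lemma 5 applies. If $d>0$, then $B(q_j,r)\subset D_j$ for large $j$, and by (E) we can take $\widetilde F_j=\mathrm{id}$ and $c=r/2$. ∎

## 7. Induction on the type

Call a polynomial in $z,\bar z$ *mixed* if all its monomials are divisible by $z\bar z$. Write $\|\cdot\|$ for the maximum modulus of the coefficients. Fix an integer $\ell\ge2$.

A *normalized sequence* consists of sets $D_j=\{\rho_j<0\}$ in a fixed neighborhood of $0$, and points $q_j=-d_j\mathbf e$ with $0<d_j\to0$, subject to the following conditions.

1. We have $\rho_j=u+R_j(z,\zeta,v)$, the functions $\rho_j$ converge in $C^\infty$ to a function $\rho$, and the $D_j$ are Levi pseudoconvex along $\{\rho_j=0\}$.
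2. The Taylor polynomial of $R_j$ of degree $\ell$ at $0$ is
$$P_j(z)+|\zeta|^2+2\operatorname{Re}\sum_a\zeta_ab^a_j(z)+E_j,\tag{7.1}$$
where $P_j$ and $b_j=(b_j^a)$ are mixed. Each monomial of $E_j$ either is divisible by $v$ and has degree at least 2, or is at least quadratic in $(\zeta,\bar\zeta)$ and has degree at least 3.
3. The polynomial $\lim P_j$ is not zero.

The *order* of the sequence is the lowest degree occurring in $\lim P_j$. It lies between $2$ and $\ell$.

**Lemma 7.** *Consider a normalized sequence and positive numbers $\mu_j,\lambda_j\to0$ with $\mu_j^\ell\le\lambda_j$. Suppose that $\widehat P_j(z)=\lambda_j^{-1}P_j(\mu_jz)$ converges to $P$. Then $\widehat b_j(z)=\lambda_j^{-1/2}b_j(\mu_jz)$ tends to $0$, the polynomial $P$ is subharmonic, and*
$$\widehat R_j:=\lambda_j^{-1}R_j(\mu_jz,\lambda_j^{1/2}\zeta,\lambda_jv)\to P(z)+|\zeta|^2\quad\text{in }C^\infty_{\rm loc}.$$

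*Proof.* All derivatives of $\widehat R_j$ of order greater than $\ell$ tend to zero locally uniformly. So do the rescaled monomials of $E_j$.

Suppose that $\widehat b_j\to b$ along a subsequence. Then $\widehat R_j$ converges smoothly to $P+|\zeta|^2+2\operatorname{Re}\sum\zeta_ab^a$. The limit hypersurface is pseudoconvex and this function does not depend on $v$, so the function is plurisubharmonic. In particular,
$$P_{z\bar z}+2\operatorname{Re}\sum_a\zeta_ab^a_{z\bar z}\ge0\quad\text{for all }z,\zeta.$$
Hence $P$ is subharmonic and $b_{z\bar z}=0$. As $b$ is mixed, $b=0$.

It remains to exclude $\|\widehat b_j\|\to\infty$ along a subsequence. In that case replace $\lambda_j$ by $\lambda_j\|\widehat b_j\|^2=\|b_j(\mu_jz)\|^2$, which is larger and still tends to $0$. The new $\widehat P_j$ tend to $0$ and the new $\widehat b_j$ have norm $1$. This contradicts the previous paragraph. ∎

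**Theorem 8.** *Every normalized sequence has a magnifiable subsequence.*

*Proof.* We use induction on the order $m$.

*Step 1: the next scale.* Let $P_{j,k}$ and $b_{j,k}$ be the homogeneous parts of degree $k$, and let $H=\lim P_{j,m}\ne0$. Put
$$\lambda_j=\max\Big(d_j,\ \max_{k<m}\|P_{j,k}\|^{m/(m-k)}\Big),\qquad\mu_j=\lambda_j^{1/m}.\tag{7.2}$$
Then $\lambda_j\to0$. Pass to a subsequence along which $\widehat P_j\to P$ and $d_j/\lambda_j\to d\in[0,1]$. The polynomial $P$ has degree $m$ and top-degree part $H$.

By Lemma 7, $P$ is subharmonic, and hence so is $H$. Being mixed and nonzero, $H$ is not harmonic. In particular $m$ is even. The same lemma gives $\widehat\rho_j(x):=\lambda_j^{-1}\rho_j(\lambda_j\cdot x)\to\rho_P(x)$ smoothly on compact sets. Put $\widehat D_j=\lambda_j^{-1}\cdot D_j$ and $\widehat q_j=\lambda_j^{-1}\cdot q_j$.

If $d=0$, then (7.2) forces $P$ to have a nonzero term of degree less than $m$. This cannot happen for $m=2$. When it happens, $(\widehat D_j,\widehat q_j)$ is a normalized sequence of smaller order, and by induction we pass to a magnifiable subsequence. In every case, Lemma 6 applies to $(\widehat D_j,\widehat q_j)$. Fix $\varepsilon'$ and $\Theta$ from that lemma.

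*Step 2: containment in the cone.* Let
$$\Pi_j=u+\sum_{k\le m}P_{j,k}+|\zeta|^2+2\operatorname{Re}\sum_a\sum_{k\le m/2}\zeta_ab^a_{j,k}.$$
By (7.1) and Taylor's theorem, $|\rho_j-\Pi_j|\le CN^{1+1/m}$ near $0$, uniformly in $j$. Since $\widehat b_j\to0$, we have $b_{j,k}\to0$ for $k\le m/2$. Thus $\Pi_j\to\rho_H$, and
$$|\rho-\rho_H|\le CN^{1+1/m}.\tag{7.3}$$
The polynomials $\lambda_j^{-1}\Pi_j(\lambda_j\cdot x)$ converge coefficientwise to $\rho_P$, and their monomials are $O(1+N)$. Hence, as long as $\lambda_jN$ is below a fixed small constant,
$$|\widehat\rho_j-\rho_P|\le o(1)\,(1+N)+C(\lambda_jN)^{1/m}N.\tag{7.4}$$

Choose a small $r_0>0$ with $Cr_0^{1/m}<\varepsilon'/4$, and set
$$U_0=\{N<r_0\},\qquad E=U_0\cap\mathcal C(\varepsilon'/2).$$
By (7.3), $E$ contains $\{x\in U_0:\rho\le0\}\setminus\{0\}$. We have $|\rho_P-\rho_H|\lesssim(1+N)^{1-1/m}$. Together with (7.4), this gives a constant $C_1>0$ such that, for large $j$,
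$$\lambda_j^{-1}\cdot\big((D_j\cap U_0)\cup E\big)\subset\{\rho_H<\tfrac12\varepsilon'N+C_1\}.$$
Take the corresponding $h,N_1,T$ from Lemma 6, and put
$$X_j=(D_j\cap U_0)\cup\big(E\cap\{N>N_1\lambda_j\}\big).$$
These sets satisfy condition (a) of §5. For large $j$, the sets $\widehat X_j=\lambda_j^{-1}\cdot X_j$ satisfy (6.1) with respect to $\widehat D_j$.

*Step 3: the magnifying maps.* Let $\eta>0$. For a number $\nu\in(0,T)$ to be chosen, put $A_j=\nu/\lambda_j$. Then $N/A_j\le r_0/\nu$ on $\widehat X_j$, and $A_j>T$ for large $j$. Let $G_j$ be as in Lemma 6. By Proposition 3(iv), for $x\in X_j$,
$$\frac\nu T\cdot G_j(\lambda_j^{-1}\cdot x)=\frac\nu{\lambda_jT}\cdot\Theta_{\nu,\lambda_jT}(x-\lambda_jh\mathbf e)+\frac{\nu h}T\,\mathbf e.$$
The points $x-\lambda_jh\mathbf e$ lie in a fixed bounded subset of $\mathcal C(\varepsilon')$. By Proposition 3(iii), we can fix $\nu$ so small that this map is within $\eta/2$ of the identity on $X_j$ for all large $j$.

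With $\nu$ fixed, take $\widetilde F_j$ and $c$ from Lemma 6 with tolerance $\eta/2$. Define
$$F_j(x)=\frac\nu T\cdot\widetilde F_j\big(G_j(\lambda_j^{-1}\cdot x)\big).$$
This is an embedding of $X_j$. Dilation by $\nu/T$ is a linear map whose singular values lie in $[\nu/T,1]$. Therefore $|F_j-\mathrm{id}|<\eta$, and
$$F_j(D_j\cap U_0)\supset B\big(F_j(q_j),\,c\nu/T\big).$$
The radius is independent of $j$, so (b) and (c) hold. ∎

## 8. Proofs of Theorems A, B and C

If $F$ embeds $\Omega$ onto a bounded set containing $B(F(q),c)$, then
$$S_\Omega(q)\ge c/\operatorname{diam}F(\Omega).\tag{8.1}$$

**Proof of Theorem B.** It suffices to show that every sequence $q_j\to p$ in $\Omega$ has a subsequence along which $S_\Omega$ is bounded below.

Let $p_j$ be the boundary point nearest to $q_j$. By a translation and a unitary map, send $p_j$ to $0$ and the outer normal to $\mathbf e$. Then $q_j=-d_j\mathbf e$, and $\Omega$ is given near $0$ by $u+R_j(z,\zeta,v)<0$, where $R_j$ vanishes to second order. By the rank hypothesis, a linear change in $(z,\zeta)$, uniformly bounded together with its inverse, brings the Levi form at $0$ to $c_j|z|^2+|\zeta|^2$.

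Now normalize the terms of degree $k=2,\dots,\ell$ of $R_j(z,\zeta,0)$ in turn, where $\ell$ is an integer at least as large as the type at $p$.

- A substitution $w\mapsto w+f(z,\zeta)$, with $f$ holomorphic and homogeneous of degree $k$, removes the pluriharmonic terms of degree $k$.
- For $k\ge3$, a substitution $\zeta\mapsto\zeta+az^{k-1}$ with $a\in\mathbb C^{n-2}$ removes the terms $\bar\zeta_iz^{k-1}$ and their conjugates.

All other changes to $R_j(z,\zeta,0)$ have degree greater than $k$. These substitutions fix the $w$-axis pointwise, and their coefficients are bounded in $j$.

After passing to a subsequence, we obtain polynomial automorphisms $\Gamma_j$ of $\mathbb C^n$, converging to an automorphism $\Gamma$, such that $(\Gamma_j(\Omega),\Gamma_j(q_j))$ satisfies conditions 1 and 2 of §7 near $0$. The $z$-axis has order of contact at most $\ell$ with $\Gamma(\partial\Omega)$ at $0=\Gamma(p)$. This gives condition 3.

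By Theorem 8, a subsequence is magnifiable. The compact set $Z$ of Lemma 5 is disjoint from $\Gamma(\overline\Omega)$, so $\Gamma(\overline\Omega)$ has a Stein neighborhood $W$ that misses $Z$. For large $j$, the sets $Y_j=\Gamma_j(\Omega)$ lie in one compact subset of $W$. Apply Lemma 5 with $G_j=\mathrm{id}$ and $\eta=1$, and then apply (8.1). ∎

**Proof of Theorem A.** A smoothly bounded pseudoconvex domain of finite type has property (P) by Catlin [Ca1]. Its closure therefore has a basis of Stein neighborhoods by Sibony [Si]. So Theorem B applies at every boundary point. On compact subsets of $\Omega$, (8.1) with $F=\mathrm{id}$ gives a lower bound. Compactness of $\overline\Omega$ completes the proof. ∎

**Proof of Theorem C.** Suppose that $S_{M_{P_j}}(q_j)\to0$, with the degrees of the $P_j$ bounded. By translating and absorbing pluriharmonic terms into $w$, we may assume that $P_j$ is mixed and $q_j=-d_j\mathbf e$ with $d_j>0$. Pass to a subsequence of constant degree, again denoted $m$.

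Rescale $z$ so that $\|P_{j,m}\|=1$, and then dilate by $\lambda_j^{-1}$, with $\lambda_j$ as in (7.2). Now $\|P_j\|\le1$ and $d_j\le1$. Along a subsequence, $P_j\to P$ and $d_j\to d$. The polynomial $P$ is subharmonic of degree $m$, and its top-degree part $H$ is not harmonic.

If $d=0$, the sequence is normalized, and by Theorem 8 we may assume it is magnifiable. So Lemma 6 applies in both cases. For a suitable $C_1$ and large $j$, we have $|P_j-H|\le\frac12\varepsilon'|z|^m+C_1$. Hence (6.1) holds with $X_j=D_j=M_{P_j}$, and we take $A_j=\infty$. Lemma 6 and (8.1) bound $S_{M_{P_j}}(q_j)$ from below, a contradiction. ∎

## 9. Sharpness

Let $C_\Omega\le K_\Omega$ be the infinitesimal Carathéodory and Kobayashi metrics. If $f:\Omega\to\mathbb B^n$ is an embedding with $f(q)=0$ and $f(\Omega)\supset r\mathbb B^n$, then $rK_\Omega(q;X)\le|df_qX|\le C_\Omega(q;X)$. Therefore
$$S_\Omega(q)\,K_\Omega(q;X)\le C_\Omega(q;X).\tag{9.1}$$

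**Corank two.** For completeness, here is a simple instance of the obstruction in [FR]. The pseudoconvex domain
$$\Omega=\{|z_1|^6+|z_2|^6+|z_1z_2|^2+|w|^2<1\}\subset\mathbb C^3$$
has compact real-analytic boundary, so it has finite type. Let $q=(0,0,\sqrt{1-\delta})$. Linear discs give $K_\Omega(q;e_i)\le\delta^{-1/6}$ for the first two coordinate vectors.

If a disc $f$ in $\Omega$ has $f(0)=q$ and $f'(0)=\mu(e_1+e_2)$, then Parseval's identity for $f_1f_2$ and $f_3$ gives $|\mu|^4\le\delta$. Thus $K_\Omega(q;e_1+e_2)\ge\delta^{-1/4}$. Since $C_\Omega$ is subadditive, (9.1) yields $S_\Omega(q)\le2\delta^{1/12}\to0$.

**Proof of Theorem D.** *Construction.* Let $L$ be a smooth radial subharmonic function on $\mathbb C$ equal to $\log|z|$ for $|z|\ge1$. Put $L_j(z)=L(jz)-\log j$, so that
$$\log|z|\le L_j(z)\le\log\max(|z|,1/j).$$
For $j\ge2$, let $c_j=2^{-j}$, $a_j=c_j/(4j)$ and $y_j(z)=(z-c_j)/a_j$. The discs $\Delta_j=\{|y_j|<j\}$ are disjoint and lie in the unit disc. The function
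$$\varphi_j=L_j(y_j-1)+L_j(y_j+1)$$
is smooth and subharmonic, and it is harmonic outside a compact subset of $\Delta_j$.

Choose $\epsilon_j>0$ so that $\varphi=\sum\epsilon_j\varphi_j$ converges in $C^\infty_{\rm loc}$. Let $\chi$ be smooth, convex, nondecreasing and unbounded, with $\chi=0$ on $[0,1]$. Then
$$\Omega=\{|w|^2e^{2\varphi(z)}+\chi(|z|^2)<1\}$$
is a smoothly bounded pseudoconvex domain.

On $\Delta_j$, write $\varphi-\epsilon_j\varphi_j=\operatorname{Re}g_j$ with $g_j$ holomorphic. For $|z|<j$ define
$$T_j(z,w)=\big(c_j+a_jz,\ \exp(\epsilon_jw-g_j(c_j+a_jz))\big).$$
The point $T_j(z,w)$ lies in $\Omega$ exactly when $\operatorname{Re}w+L_j(z-1)+L_j(z+1)<0$. So each compact subset of $\mathcal M=\{|e^w(1-z^2)|<1\}$ is mapped into $\Omega$ for large $j$. Put $q_j=T_j(0,-1)$ and $X_j=\partial_zT_j(0,-1)$.

*The Carathéodory length of $X_j$ tends to zero.* By Montel's theorem, it suffices to show that $\partial_zf(0,-1)=0$ for every bounded holomorphic function $f$ on $\mathcal M$. The curve $z^2=1-e^{-1-w}$ lies in $\mathcal M$. Along it, $f(z,w)+f(-z,w)$ and $f(z,w)f(-z,w)$ are bounded entire functions of $w$, hence constant. So $f$ takes at most two values on the curve and is locally constant there. The curve is smooth at $(0,-1)$ with tangent $\partial_z$, which proves the claim.

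*The Kobayashi length of $X_j$ is bounded below.* The plurisubharmonic function
$$U_j=\epsilon_j^{-1}\big(\log|w|+\varphi-\epsilon_j\varphi_j\big)+\log|y_j^2-1|$$
is negative on $\Omega$, and $U_j(q_j)=-1$. Let $f:\mathbb D\to\Omega$ be holomorphic with $f(0)=q_j$ and $f'(0)=\mu X_j$. Put $y=y_j\circ f_1$, so that $y(0)=0$ and $y'(0)=\mu$.

If $y(t_0)=\pm1$, then $U_j\circ f\le\log|t-t_0|+O(1)$ near $t_0$. Comparison with the Green function of the disc gives $-1\le\log|t_0|$. Thus $y$ omits $\pm1$ on $|t|<1/e$. By Landau's theorem, $|\mu|$ is bounded by an absolute constant. Hence $\inf_jK_\Omega(q_j;X_j)>0$.

By (9.1), $S_\Omega(q_j)\to0$. ∎
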